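\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pind}{\operatorname{p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mythm}{Theorem}
\renewcommand{\themythm}{\Alph{mythm}}
\newtheorem{mycor}[mythm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mean curvature flow and area-enlargeable manifolds]{Graphical mean curvature flow and area-enlargeable manifolds}
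\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study maps of small $2$-dilation by running the graphical mean curvature flow while the domain develops a neckpinch. We prove that, up to homotopy, such maps extend over cells of dimension at least three with a linear bound on the $2$-dilation, uniformly over all coverings. It follows that area-enlargeability of a closed manifold depends only on its fundamental class in rational group homology. In addition, we construct closed area-enlargeable spin manifolds $M$ for which $M\times M$ is not area-enlargeable. Hence area-enlargeability is strictly weaker than enlargeability, and there are essential manifolds that are not area-enlargeable. These results answer two questions of Hanke.
\end{abstract}

\maketitle

\section{Introduction and summary}

\noindent Let $f$ be a smooth map between Riemannian manifolds with singular values $\lambda_1\ge\lambda_2\ge\cdots$. Its Lipschitz constant is $\sup\lambda_1$, and its \emph{$2$-dilation}
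$$\Dil_2(f):=\sup\lambda_1\lambda_2$$
is the largest factor by which it stretches areas. A map that contracts lengths also contracts areas, but a map of small $2$-dilation may stretch one direction as much as it likes. Gromov and Lawson \cite{GL80,GL83} based a notion of largeness on each of the two quantities.

We call a map into a pointed manifold $(N,*)$ \emph{compactly supported} if it equals $*$ outside a compact set. Coverings are connected and carry the lifted metric.

\begin{definition}
Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\ge2$.
\begin{enumerate}[\normalfont(a)]
\item $M$ is \emph{enlargeable} if for each $\varepsilon>0$ some covering of $M$ admits a compactly supported $\varepsilon$-Lipschitz map of non-zero degree to the unit sphere $\Sp^n$.
\item $M$ is \emph{area-enlargeable} if for each $\varepsilon>0$ some covering of $M$ admits a compactly supported smooth map $f$ of non-zero degree to $\Sp^n$ with $\Dil_2(f)\le\varepsilon$.
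\item $M$ is \emph{essential} if the classifying map sends $[M]$ to a non-zero class in $H_n(B\pi_1(M);\Q)$.
\end{enumerate}
\end{definition}

These properties do not depend on the metric. Gromov and Lawson proved that area-enlargeable spin manifolds carry no metric of positive scalar curvature, and Hanke and Schick \cite{HS06,HS07} proved that area-enlargeable manifolds are essential. Thus (a)$\Rightarrow$(b)$\Rightarrow$(c). Brunnbauer and Hanke \cite{BH} showed that enlargeability is \emph{homologically invariant}, that is, it depends only on the image of $[M]$ in $H_n(B\pi_1(M);\Q)$. From this they obtained essential manifolds that are not enlargeable. Their method extends maps over cells by coning, which controls the Lipschitz constant but not the $2$-dilation, and they remark that the area version seems to behave less favourably. This leaves three questions.
\begin{enumerate}[(Q1)]
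\item Is area-enlargeability homologically invariant?
\item Is every essential manifold area-enlargeable?
\item Is every area-enlargeable manifold enlargeable?
\end{enumerate}
The first two are stated as open by Hanke in \cite[Sections 3 and 5]{Hanke}. If only finite coverings are admitted, (Q2) has a negative answer by \cite{HS06}. To our knowledge, (Q3) has also remained undecided.

The topology of maps of small $2$-dilation was studied by Gromov \cite{G96}, who showed that they are null-homotopic when domain and target are compact and simply connected; see the account in \cite{Guth07}. Tsui and Wang \cite{TW} obtained the sharp statement for spheres of equal dimension by deforming the graph with the mean curvature flow. Assimos, Savas-Halilaj and Smoczyk \cite{ASS} analysed this flow for two-dimensional targets by means of the function
\begin{equation}\label{defp}
\pind=\frac{2(1-\lambda_1^2\lambda_2^2)}{(1+\lambda_1^2)(1+\lambda_2^2)}.
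\end{equation}
They showed that its positivity is preserved as soon as the bi-Ricci curvature of the domain dominates the curvature of the target. No sign is needed for this, a lower bound for $\pind$ controls the $2$-dilation and the gradient at once, and a blow-up argument then gives long-time existence. Lee, Tam and Wan \cite{LTW} studied the flow in evolving backgrounds and coupled it with the Ricci flow.

We apply the idea of \cite{ASS} to a domain in which an embedded sphere of dimension at least two shrinks to a point in finite time. The positive curvature of the sphere pays for the shrinking. The negative curvature of the neck is integrable in time, and we offset it by shrinking the target by a bounded factor. So $\pind$ stays bounded from below up to the singular time. The $2$-dilation grows at most by a fixed factor, while the map becomes almost constant on the sphere, no matter how large its gradient was initially.

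The main results are Theorems \ref{extension}, \ref{invariance} and \ref{example}, which are stated in Section \ref{results} together with their corollaries. Theorem \ref{extension} is an extension theorem for the $2$-dilation, and Theorem \ref{invariance} answers (Q1) in the affirmative. Theorem \ref{example} gives negative answers to (Q2) and (Q3); its proof combines Theorem \ref{extension} with Raghunathan's central extensions that are not residually finite. The proofs are given in Section \ref{proofs}.

\section{Extension of maps and area-enlargeability}\label{results}

\noindent All homotopies between compactly supported maps are required to be compactly supported. A map is \emph{$2$-connected} if it is bijective on $\pi_1$ and surjective on $\pi_2$. If $c:U\to V$ is a map and $\hat V\to V$ a covering, we write $\hat U$ for the induced covering of $U$ and $\hat c:\hat U\to\hat V$ for the lift of $c$.

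\begin{mythm}\label{extension}
Let $c:U\to V$ be a smooth $2$-connected map between compact connected Riemannian manifolds, possibly with boundary and of any dimensions. Let $(N,*)$ be a closed pointed Riemannian manifold of dimension at least two. Then there are constants $\varepsilon_0,C>0$ with the following property. For every covering $\hat V\to V$, every $\varepsilon\in(0,\varepsilon_0]$ and every compactly supported smooth map $f:\hat U\to N$ with $\Dil_2(f)\le\varepsilon$, there is a compactly supported smooth map $f':\hat V\to N$ such that
$$\Dil_2(f')\le C\varepsilon\quad\text{and}\quad f'\circ\hat c\simeq f.$$
\end{mythm}

\begin{remark}
The constants depend neither on the covering nor on the Lipschitz constant of $f$. When $V$ is a disc we recover Gromov's theorem quoted above. The result fails for cells of dimension two: the covering $\Sp^1\times\R$ of the torus has maps of degree one to $\Sp^2$ with arbitrarily small $2$-dilation, and these do not extend to $D^2\times\R$. It also fails for the $3$-dilation, since there are homotopically non-trivial maps $\Sp^4\to\Sp^3$ of arbitrarily small $3$-dilation \cite{Guth13}.
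\end{remark}

\begin{mythm}\label{invariance}
For each finitely presented group $\Gamma$ and each $n\ge2$ there is a vector subspace $H_n^{\rm sm}(\Gamma)\subset H_n(B\Gamma;\Q)$ with the following property. If $M$ is a closed connected oriented $n$-manifold and $c:M\to B\Gamma$ is bijective on $\pi_1$, then
$$M\text{ is area-enlargeable}\iff c_*[M]\notin H_n^{\rm sm}(\Gamma).$$
The same holds, with other subspaces, if only finite coverings or only the universal covering are admitted.
\end{mythm}

\begin{mycor}
Let $u:M\to M'$ be a map of non-zero degree between closed connected oriented $n$-manifolds that is bijective on $\pi_1$. Then $M$ is area-enlargeable if and only if $M'$ is.
\end{mycor}

\begin{proof}
The two fundamental classes span the same subspace of $H_n(B\pi_1(M');\Q)$, so Theorem \ref{invariance} applies.
\end{proof}

\begin{remark}
One can define $k$-enlargeability by contracting $k$-dimensional volumes. For $k\ge3$ it is not homologically invariant, because the product of an enlargeable manifold with $\Sp^2$ is $k$-enlargeable but not essential \cite{BH}. Thus Theorem \ref{invariance} decides the only remaining case.
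\end{remark}

\begin{mythm}\label{example}
In every sufficiently large dimension there is a closed connected spin manifold $M$ such that:
\begin{enumerate}[\normalfont(a)]
\item $M$ is area-enlargeable, and the coverings can be chosen finite.
\item $M\times M$ is essential, but not area-enlargeable.
\end{enumerate}
\end{mythm}

\begin{mycor}
In every sufficiently large dimension there is a closed spin manifold that is area-enlargeable but not enlargeable.
\end{mycor}

\begin{proof}
Take $M$ from Theorem \ref{example}. Products of enlargeable manifolds are enlargeable, as one sees by composing with a smash map $\Sp^n\times\Sp^n\to\Sp^{2n}$. If $M$ were enlargeable, $M\times M$ would therefore be area-enlargeable.
\end{proof}

\begin{remark}
We do not determine the smallest dimension in which such examples exist. Our examples also say nothing about the variant of (Q3) in which only the universal covering is admitted.
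\end{remark}

\section{Geometry of graphs in an evolving background}\label{graphs}

\noindent In this section and the next, $Z$ is a closed connected manifold of dimension $m\ge2$ and $\hat Z$ is a covering of $Z$. Moreover, $(N,h)$ is a closed manifold of dimension $n\ge2$ with base point $*$, scaled so that its sectional curvatures are at most $1$.

\subsection{The background metrics and the flow}

\begin{definition}\label{admissible}
A smooth family $\{g_t\}_{t\in[0,1)}$ of metrics on $Z$ is \emph{admissible} if there is a smooth function $b:[0,1)\to[0,\infty)$ with finite integral such that:
\begin{enumerate}[\normalfont(A)]
\item The sectional curvatures of $g_t$ are at least $-b(t)$.
\item $\partial_tg_t+\Ric_{g_t}\ge-2b(t)g_t$.
\end{enumerate}
\end{definition}

Fix an admissible family and lift it to $\hat Z$. Set
\begin{equation}\label{radius}
a:=m(b+1),\quad I:=\int_0^1a\,dt,\quad R(t):=R_0\,e^{-\int_0^ta},\quad h_t:=R(t)^2h,
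\end{equation}
where $R_0\ge e^I$ is a constant. Since $R\ge1$, the sectional curvatures of $h_t$ are at most $1$.

We deform a compactly supported smooth map $f_0:\hat Z\to N$ by
\begin{equation}\label{mcf}
\partial_tf=\gamma^{ij}(\nabla df)_{ij},\qquad\gamma:=g_t+f^*h_t,\tag{MCF}
\end{equation}
where $\nabla df$ is formed with the connections of $g_t$ and $h$. Up to tangential diffeomorphisms, the graphs then move by their mean curvature in $(\hat Z\times N,g_t\oplus h_t)$.

The system is quasilinear with scalar principal part, and $(\hat Z,g_t)$ has bounded geometry on compact subintervals of $[0,1)$. By standard parabolic theory there is a solution on a maximal interval $[0,T)$, $0<T\le1$, all of whose derivatives are bounded on $\hat Z\times[0,T']$ for each $T'<T$. By the Schauder estimates, $T<1$ is possible only if $|df|+|\nabla df|$ is unbounded as $t\to T$.

\subsection{Singular value decomposition}

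At a given point choose orthonormal bases $\{\alpha_i\}$ for $g_t$ and $\{\beta_i\}$ for $h_t$ with $df(\alpha_i)=\lambda_i\beta_i$ and $\lambda_1\ge\lambda_2\ge\cdots$. We put $\lambda_i=0$ for $i>\min\{m,n\}$. The vectors
$$e_i:=\frac{\alpha_i\oplus\lambda_i\beta_i}{\sqrt{1+\lambda_i^2}}\quad(i\le m),\qquad\xi_l:=\frac{-\lambda_l\alpha_l\oplus\beta_l}{\sqrt{1+\lambda_l^2}}\quad(l\le n)$$
are orthonormal bases of the tangent and normal spaces of the graph. Let $A^l_{ik}$ be the components of the second fundamental form $A$, and define
$$S_i:=\frac{1-\lambda_i^2}{1+\lambda_i^2},\qquad T_i:=\frac{2\lambda_i}{1+\lambda_i^2},\qquad w_i:=\frac1{1+\lambda_i^2}.$$
Then $S_i^2+T_i^2=1$. The numbers $S_1\le\dots\le S_m$ are the eigenvalues, with respect to $\gamma$, of the tensor $S:=g_t-f^*h_t$. The function \eqref{defp} is $\pind=S_1+S_2\le2$. Note that
\begin{equation}\label{pbounds}
\pind\ge\pind_0>0\quad\text{implies}\quad\lambda_1^2\le\frac2{\pind_0}\quad\text{and}\quad\lambda_1^2\lambda_2^2\le1-\frac{\pind_0}2.
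\end{equation}

Parametrize the graphs by their normal motion. Extend $\{e_i\}$ to a local orthonormal frame, by radial parallel transport in space and by Uhlenbeck's trick in time. Then, at the given point and for $i=1,2$,
\begin{align}
\nabla_{e_k}S(e_i,e_i)&=-2T_iA^i_{ik},\label{gradS}\\
(\partial_t-\Delta)S(e_i,e_i)&=2\sum_{k,l}(S_i+S_l)(A^l_{ik})^2+T_i^2\,\mathcal E_i,\label{evolS}
\end{align}
where $\Delta$ is the Laplacian of the graph and
$$\mathcal E_i:=a+\tfrac12\,\partial_tg_t(\alpha_i,\alpha_i)+\sum_{k\ne i}w_k\big(\sigma_{ik}-\lambda_k^2\sigma^N_{ik}\big).$$
Here $\sigma_{ik}$ and $\sigma_{ik}^N$ are the sectional curvatures of $\alpha_i\wedge\alpha_k$ and $\beta_i\wedge\beta_k$. Equation \eqref{evolS} is the local computation \cite[Lemma 3.1]{LTW} with $\partial_th_t=-2ah_t$. For static metrics it goes back to \cite{TW}.

\section{Estimates for the flow}\label{estimates}

\subsection{First order estimates}

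We begin with the behaviour at infinity, which is relevant only if $\hat Z$ is non-compact.

\begin{lemma}\label{decay}
Let $T'<T$. Then $f_t(x)\to*$ and $df_t(x)\to0$ as $x\to\infty$, uniformly for $t\in[0,T']$.
\end{lemma}

\begin{proof}
Embed $(N,h)$ isometrically in a euclidean space and put $u:=|f-*|^2$. The function $e:=\gamma^{ij}h(\partial_if,\partial_jf)$ is at most $m$. From \eqref{mcf} we get
$$(\partial_t-\gamma^{ij}\nabla_i\nabla_j)u\le e\,(-2+C\sqrt u)\le C'u,$$
where $C$ and $C'$ depend only on $m$ and the embedding. Let $\varrho\ge0$ be a smooth proper function on $\hat Z$ with bounded gradient and Hessian. For large $C_1$ and $C_2$, the function $C_1e^{C_2t-\varrho}$ is a supersolution that dominates $u$ at $t=0$. Since $u$ is bounded, the maximum principle gives $u\le C_1e^{C_2t-\varrho}$. The claim for $df$ follows by interpolation with the bound on $\nabla df$.
\end{proof}

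\begin{lemma}\label{preserve}
If $\pind_0:=\inf_{t=0}\pind>0$, then $\pind\ge\pind_0$ on $\hat Z\times[0,T)$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{decay}, $\pind$ tends to $2$ at infinity. So there is a first time at which $\pind$ attains some value in $(0,\pind_0)$ at some point. The local function $\tilde{\pind}:=S(e_1,e_1)+S(e_2,e_2)$ satisfies $\tilde{\pind}\ge\pind$, with equality at this point. Hence, at this point,
\begin{equation}\label{touch}
(\partial_t-\Delta)\tilde{\pind}\le0\quad\text{and}\quad T_1A^1_{1k}+T_2A^2_{2k}=0\ \text{ for all }k.
\end{equation}
Since $0<\pind<2$, we also have $\lambda_2<1$, $T_1>0$ and
$$T_1^2-T_2^2=\pind\,(S_2-S_1)\ge0.$$

First consider the terms of \eqref{evolS} that are quadratic in $A$, following \cite{TW}. For $l\ne i$ we have $S_i+S_l\ge\pind>0$. The remaining terms add up to
$$4\sum_k\big(S_1(A^1_{1k})^2+S_2(A^2_{2k})^2\big).$$
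This sum is non-negative, because $S_2\ge|S_1|$ and, by \eqref{touch}, $|A^1_{1k}|\le|A^2_{2k}|$.

Now we turn to the curvature terms. We have $w_k\in[\frac12,1]$ for $k\ge2$, and $w_1+w_2=1+\pind/2\in[1,2]$. Furthermore, $w_k\lambda_k^2\sigma^N_{ik}\le1$. Write $\mathcal D:=\partial_tg_t+\Ric_{g_t}$. Conditions (A) and (B) give
\begin{align*}
\mathcal E_1&\ge a+\tfrac12\mathcal D(\alpha_1,\alpha_1)+\sum_{k\ge2}\big(w_k-\tfrac12\big)\sigma_{1k}-(m-1)\\
&\ge a-\tfrac{m+1}2\,b-(m-1)\ge1
\end{align*}
and
\begin{align*}
\mathcal E_1+\mathcal E_2&\ge2a+\tfrac12\mathcal D(\alpha_1,\alpha_1)+\tfrac12\mathcal D(\alpha_2,\alpha_2)+(w_1+w_2-1)\sigma_{12}\\
&\qquad+\sum_{k\ge3}\big(w_k-\tfrac12\big)(\sigma_{1k}+\sigma_{2k})-2(m-1)\\
&\ge2a-(m+1)b-2(m-1)\ge1.
\end{align*}
Therefore
$$(\partial_t-\Delta)\tilde{\pind}\ge(T_1^2-T_2^2)\,\mathcal E_1+T_2^2\,(\mathcal E_1+\mathcal E_2)\ge T_1^2>0,$$
which contradicts \eqref{touch}.
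\end{proof}

\begin{remark}
If $n=2$ and $\pind=0$, then $w_1+w_2=1$ and $w_k=1$ for $k\ge3$. The curvature part of $\mathcal E_1+\mathcal E_2$ is then the bi-Ricci curvature of $\alpha_1\wedge\alpha_2$ minus the curvature of $N$, which is the quantity found in \cite{ASS}. In higher codimension the weights $w_k$ may drop to $\frac12$. This is why (B) contains $\Ric$ instead of the term $2\Ric$ of the Ricci flow.
\end{remark}

\subsection{Long-time existence}

For compact $\hat Z$ we could quote \cite{LTW}. To include infinite coverings, we use a blow-up argument and the following Bernstein type lemma, whose proof follows Wang \cite{Wang}.

\begin{lemma}\label{bernstein}
Let $u:\R^m\times(-\infty,0]\to\R^n$ be a smooth solution of the graphical mean curvature flow with $Du$ and $D^2u$ bounded and $\lambda_1\lambda_2\le1-\delta$ for some $\delta\in(0,1)$. Then each $u(\cdot,t)$ is affine.
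\end{lemma}

\begin{proof}
The function $\psi:=\frac12\sum_i\log(1+\lambda_i^2)$ is non-negative and bounded. By \cite{Wang,TW} it satisfies
$$(\partial_t-\Delta)\psi=-|A|^2-\sum_{i,k}\lambda_i^2(A^i_{ik})^2-2\sum_{k,\,i<j}\lambda_i\lambda_jA^i_{jk}A^j_{ik}\le-\delta|A|^2.$$
We may assume $u(0,0)=0$. Let $\rho:=(4\pi|t|)^{-m/2}e^{-|X|^2/4|t|}$, and let $\Theta(t)$ be the integral of $\rho$ over the graph at time $t<0$. This function is bounded, because the graphs are uniformly Lipschitz. By Huisken's monotonicity formula \cite{Huisken,EH}, $\Theta$ is non-increasing, $\Theta(t)\to1$ as $t\to0$, and
$$\frac d{dt}\int\psi\rho\le-\delta\int|A|^2\rho.$$
So $\int|A|^2\rho$ is integrable over $(-\infty,-1]$, and there are times $t_j\to-\infty$ with $|t_j|\int|A|^2\rho\to0$.

Scale the graph at time $t_j$ by $|t_j|^{-1/2}$. We obtain graphs of uniformly Lipschitz maps $u_j$. The values $u_j(0)$ are bounded because $\Theta\ge1$, and $D^2u_j\to0$ in $L^2_{\rm loc}$. By the Poincar\'e inequality, a subsequence converges to an affine map, locally uniformly and in $W^{1,2}_{\rm loc}$. Along it, $\Theta(t_j)$ tends to the Gaussian area of a plane, which is at most $1$. Hence $\Theta\equiv1$ and the flow shrinks self-similarly. In particular $|t|^{1/2}\sup|A|$ is constant in time. Since $A$ is bounded as $t\to0$, it vanishes.
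\end{proof}

\begin{proposition}\label{flow}
Let $\{g_t\}$ be admissible and $0<\varepsilon\le\frac12e^{-2I}$. Suppose $f_0:(\hat Z,g_0)\to(N,h)$ is compactly supported and $\Dil_2(f_0)\le\varepsilon$. Then, for $R_0:=(2\varepsilon)^{-1/2}$, the solution of \eqref{mcf} exists on $[0,1)$. Moreover, there is a constant $K$, depending on $f_0$ and $\varepsilon$ but not on $t$, such that the maps $f_t:(\hat Z,g_t)\to(N,h)$ are $K$-Lipschitz and satisfy
$$\Dil_2(f_t)\le2e^{2I}\varepsilon.$$
\end{proposition}

\begin{proof}
With respect to $g_0$ and $h_0$ we have $\lambda_1\lambda_2\le\frac12$, and $df_0$ is bounded. So $\pind_0>0$. Lemma \ref{preserve} and \eqref{pbounds} show that on $[0,T)$ the asserted bounds hold, with $K=(2/\pind_0)^{1/2}$. Here we used $R(t)\ge1$ and $R(t)^{-2}\le2e^{2I}\varepsilon$.

Assume that $T<1$. Then $|\nabla df|$ is unbounded. Choose $(x_j,t_j)$ with $t_j\to T$ and
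$$a_j:=|\nabla df|(x_j,t_j)\ge\tfrac12\sup_{t\le t_j}|\nabla df|,\qquad a_j\to\infty.$$
Multiply the metrics of domain and target by $a_j^2$ and rescale time accordingly around $t_j$. This does not change the singular values. The metrics $g_t$ and $h_t$ are smooth and of bounded geometry on $[0,T]$. By the Schauder estimates, a subsequence therefore converges smoothly to a solution $u:\R^m\times(-\infty,0]\to\R^n$ with $|D^2u|\le2$ and $|D^2u|(0,0)=1$. It satisfies \eqref{pbounds}, in contradiction to Lemma \ref{bernstein}.
\end{proof}

\section{A neck lemma and a sweepout lemma}\label{lemmas}

\noindent The first lemma contains the step that fails for coning. We write $D^l$ for the closed unit disc.

\begin{lemma}[Neck lemma]\label{neck}
Let $Z$ be a closed connected Riemannian manifold and $\Sp^j\times D^l\subset Z$ an embedding of codimension zero, with $j\ge2$ and $l\ge1$. There are $\varepsilon_0,C>0$ such that the following holds for every covering $\hat Z$, every $\varepsilon\in(0,\varepsilon_0]$ and every $\eta>0$. Each compactly supported smooth map $f:\hat Z\to N$ with $\Dil_2(f)\le\varepsilon$ is homotopic to a compactly supported smooth map $\bar f$ such that $\Dil_2(\bar f)\le C\varepsilon$ and $\bar f$ is $\eta$-Lipschitz on each lift of $\Sp^j\times\{0\}$.
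\end{lemma}

\begin{proof}
Let $\chi:D^l\to[0,1]$ be smooth, equal to $1$ for $|x|\le\frac14$ and to $0$ for $|x|\ge\frac12$. On $\Sp^j\times D^l$ define
$$g_t:=r^2g_{\Sp^j}+dx^2,\qquad r^2:=|x|^4+\tau\chi(x),\qquad\tau:=\frac{1-t}2.$$
Extend this to $Z$ by a metric that does not depend on $t$. Then $g_t\le g_0$. Changing only the constants, we may assume that $g_0$ is the given metric.

We claim that $\{g_t\}$ is admissible. Outside the region $|x|<\frac14$ the family extends smoothly to $t=1$, so (A) and (B) hold there with a constant $b$. Inside this region $r^2=\tau+|x|^4\ge2\tau^{1/2}|x|^2$, and hence
$$|dr|^2=\frac{4|x|^6}{r^2}\le\frac14,\qquad\frac{\Hess r}r\le\frac{\Hess r^2}{2r^2}\le\frac{6|x|^2}{r^2}\,dx^2\le3\tau^{-1/2}dx^2.$$
The eigenvalues of the curvature operator of this warped product are $0$ on planes in $D^l$, the eigenvalues of $-r^{-1}\Hess r$ on mixed planes, and
$$\frac{1-|dr|^2}{r^2}\ge\frac3{4r^2}$$
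on planes in $\Sp^j$. So the sectional curvatures are at least $-3\tau^{-1/2}$. The tensor $\partial_tg_t$ vanishes on $D^l$ and equals $-(2r^2)^{-1}g_t$ on $\Sp^j$. Since $j\ge2$, the curvature of the sphere dominates it, and
$$\partial_tg_t+\Ric_{g_t}\ge-3(j+l)\tau^{-1/2}g_t.$$
Thus (A) and (B) hold with $b(t)=C_0(1-t)^{-1/2}$ for some constant $C_0$. This function is integrable, which proves the claim.

Put $\varepsilon_0:=\frac12e^{-2I}$ and apply Proposition \ref{flow} with $f_0=f$. Since $g_t\le g_0$, the bound $\Dil_2(f_t)\le2e^{2I}\varepsilon$ also holds with respect to $g_0$. The sphere $\Sp^j\times\{0\}$ has radius $\tau^{1/2}$ at time $t$, and its lifts are spheres because $j\ge2$. With respect to $g_0$, the restriction of $f_t$ to each lift is therefore $K(2\tau)^{1/2}$-Lipschitz. Fix $t_1<1$ for which this constant is less than $\eta$.

If $\hat Z$ is compact, take $\bar f:=f_{t_1}$. Otherwise let $\vartheta$ be a compactly supported cut-off function with $|d\vartheta|\le1$ that equals $1$ on a large compact set. Outside this set, replace $f_t$ by $\exp_*(\vartheta\exp_*^{-1}f_t)$ for $t\in[0,t_1]$. By Lemma \ref{decay} this is well defined, and the differential is as small as we wish wherever the map has been changed. We obtain a compactly supported homotopy from $f$ to a map $\bar f$ with the required properties.
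\end{proof}

The second lemma is a non-sharp form of the waist inequality of Almgren and Gromov. We include the standard argument; compare \cite[Appendix 1]{G83}.

\begin{lemma}[Sweepout lemma]\label{sweep}
For each $q\ge3$ there is $\eta_q>0$ with the following property. Let $\pi:X\to Y$ be a smooth fibre bundle over an oriented $(q-2)$-manifold, whose fibres are closed oriented surfaces. Let $f:X\to\Sp^q$ be smooth and compactly supported. If the image of each fibre has area at most $\eta_q$, counted with multiplicity, then $\deg f=0$.
\end{lemma}

\begin{proof}
Triangulate $Y$. For an oriented $k$-simplex $\sigma$ let $J(\sigma):=f_*[\pi^{-1}(\sigma)]$. This is an integral current of dimension $k+2$, and $\partial J(\sigma)=J(\partial\sigma)$. Only finitely many of these currents are non-zero. After subdivision, all of them have mass at most $\eta_q$; for vertices this is the hypothesis.

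By induction on $k\le q-3$ we choose integral currents $J'(\sigma)$ of dimension $k+3$ and mass at most $C(q)\eta_q$ with
$$\partial J'(\sigma)=J(\sigma)-J'(\partial\sigma).$$
This is possible by the isoperimetric inequality in $\Sp^q$ \cite{FF}, because the right hand side is a cycle of small mass and of dimension less than $q$. If it is zero, we take $J'(\sigma)=0$.

For $k=q-2$, the cycle $J(\sigma)-J'(\partial\sigma)$ is an integer multiple of $[\Sp^q]$ of mass at most $C(q)\eta_q$. It vanishes if $\eta_q$ is small enough. When we sum over the top simplices, the terms $J'(\partial\sigma)$ cancel, and we get $\deg f\cdot[\Sp^q]=\sum_\sigma J(\sigma)=0$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Proofs of Theorem \ref{extension} and Theorem \ref{invariance}}

We will often use that the lift of a smooth map between compact manifolds is proper, with a Lipschitz constant independent of the covering. Precomposition with it multiplies $\Dil_2$ by at most a fixed constant.

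\medskip
\noindent\textbf{Proof of Theorem \ref{extension}.}
Call a smooth $2$-connected map \emph{good} if the conclusion of the theorem holds for it. This property depends only on the homotopy class, and compositions of good maps are good. A homotopy equivalence $c$ is good: $\hat c$ has a proper homotopy inverse that covers a fixed smooth homotopy inverse of $c$, and we precompose $f$ with it.

By cell trading \cite[\S7]{Cohen}, a $2$-connected map of finite connected complexes is, up to homotopy equivalence, an inclusion obtained by attaching finitely many cells of dimension at least three. It therefore suffices to treat a single cell, attached along a map $\Sp^j\to U$ with $j\ge2$, and we are free to choose the manifolds that represent the two homotopy types.

We take for $U$ a compact domain in $\R^m$ with $m>2j+1$. The attaching map is then homotopic to an embedding in the interior of $U$. Its normal bundle is stably trivial and has rank $l=m-j>j$, so it is trivial. This gives a tube $\Sp^j\times D^l\subset\operatorname{int}U$. Let $D'\subset D^l$ be the disc of radius $\frac12$. We take
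$$V:=\big(U\times[0,1]\big)\cup\big(D^{j+1}\times D'\big),$$
where the handle is attached along $\Sp^j\times D'\times\{1\}$ and the corners are rounded. The map $c$ is the inclusion of $U\times\{\frac12\}$.

Let $Z$ be the double of $U$. Smoothing the folding map gives a smooth map $Z\to U$ whose restriction to $U$ is homotopic to the identity. Pull back $\hat U$ and $f$ along this map, apply Lemma \ref{neck} with $\eta=\sqrt\varepsilon$, and restrict to $\hat U$. We get a map $\bar f\simeq f$ with $\Dil_2(\bar f)\le C\varepsilon$ that is $\sqrt\varepsilon$-Lipschitz on each lift of $\Sp^j\times\{0\}$.

Choose a smooth map $\kappa:U\to U$, homotopic to the identity by a homotopy supported in the tube, with $\kappa(s,x)=(s,0)$ on $\Sp^j\times D'$. On $\hat U\times[0,1]$ define $f'(y,\cdot):=\bar f(\hat\kappa(y))$. There $\Dil_2(f')\le C\varepsilon$.

Consider a lift of the handle. On its attaching region we have $f'(s,x)=v(s)$, where $v:\Sp^j\to N$ is $C\sqrt\varepsilon$-Lipschitz. If $\varepsilon_0$ is small, $v$ takes values in a small convex ball around a point $y_0\in v(\Sp^j)$. Fix a smooth function $\chi_0:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. On the handle set
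$$f'(\varsigma s,x):=\exp_{y_0}\big(\chi_0(\varsigma)\exp_{y_0}^{-1}v(s)\big),\qquad\varsigma\in[0,1],\ s\in\Sp^j,\ x\in D'.$$
This map is $C\sqrt\varepsilon$-Lipschitz, so its $2$-dilation is at most $C^2\varepsilon$. The pieces fit together smoothly. For all but finitely many lifts $v\equiv*$, so $f'$ is compactly supported. Finally, $f'\circ\hat c=\bar f\circ\hat\kappa\simeq f$. Hence $c$ is good.\hfill$\square$

\medskip
The passage to homology follows the scheme of \cite{BH}. Let $V$ be a compact connected manifold and $y\in H_n(V;\Q)$. For a covering $\hat V$, the transfer $\tr y$ is the locally finite class given by the full preimage of a cycle representing $y$. For a compactly supported map $f:\hat V\to\Sp^n$ put
$$\deg_yf:=\langle f^*o,\tr y\rangle,$$
where $o$ is the orientation class of $\Sp^n$ and $f^*o\in H^n_c(\hat V;\Q)$. We call $y$ \emph{small} if there is $\varepsilon>0$ such that $\deg_yf=0$ for all coverings and all such smooth $f$ with $\Dil_2(f)\le\varepsilon$. The small classes form a vector subspace. A closed oriented manifold is area-enlargeable exactly when its fundamental class is not small.

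\begin{lemma}\label{small}
Let $c:U\to V$ be a smooth map of compact connected manifolds that is bijective on $\pi_1$. Then $y\in H_n(U;\Q)$ is small if and only if $c_*y$ is small.
\end{lemma}

\begin{proof}
Every covering of $U$ is induced from a covering of $V$, and
\begin{equation}\label{natural}
\deg_y(f'\circ\hat c)=\deg_{c_*y}f'.
\end{equation}
This shows that $c_*y$ is small if $y$ is. If $c$ is $2$-connected, the converse follows from \eqref{natural} and Theorem \ref{extension}.

In general, the cokernel of $\pi_2(U)\to\pi_2(V)$ is the second relative homology group of the universal coverings. The lower relative groups vanish, so it is finitely generated over $\Z[\pi_1]$. We kill it by attaching finitely many $3$-cells to $V$, and replace the result by a homotopy equivalent compact manifold $V'$. The composition $U\to V\to V'$ is $2$-connected. If $c_*y$ is small, then so is its image in $V'$, and hence so is $y$.
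\end{proof}

\noindent\textbf{Proof of Theorem \ref{invariance}.}
By Lemma \ref{small}, smallness is well defined for classes in a finite connected complex: we test it in any homotopy equivalent compact manifold. Choose a CW model of $B\Gamma$ with finite $2$-skeleton. Its finite subcomplexes that contain the $2$-skeleton form a directed system, and all inclusions are bijective on $\pi_1$. Every class $z\in H_n(B\Gamma;\Q)$ is represented in one of them, and two representatives become equal in a larger one. By Lemma \ref{small}, either all representatives of $z$ are small or none is. Let $H_n^{\rm sm}(\Gamma)$ be the set of classes with small representatives. It is a vector subspace.

The map $c:M\to B\Gamma$ factors through one of these subcomplexes. By Lemma \ref{small} again, $[M]$ is small if and only if $c_*[M]\in H_n^{\rm sm}(\Gamma)$. No step changes the subgroup of $\Gamma$ that defines the covering, so the last assertion follows in the same way.\hfill$\square$

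\subsection{Proof of Theorem \ref{example}}

We need three published results.
\begin{enumerate}[(1)]
\item (Raghunathan \cite{Rag}, extending Deligne \cite{Deligne}; see also \cite{Toledo}.) For a suitable $d\ge3$, the connected Lie group $\Spin(2,d)$, whose fundamental group is $\Z$, contains a cocompact lattice whose preimage in the universal covering group is not residually finite.
\item (Margulis \cite[Chapter IV]{Margulis}.) A normal subgroup of a lattice in $\Spin(2,d)$, $d\ge3$, is finite or has finite index.
\item (Serre \cite{Serre}.) On a finite complex, every rational cohomology class of odd degree $k$ has a non-zero multiple that is pulled back from the orientation class of $\Sp^k$.
\end{enumerate}

\medskip
\noindent\textbf{Step 1. The construction.}
Let $G$ be a lattice as in (1). Passing to a subgroup of finite index, we may assume that it is torsion-free. Its preimage $E$ in the universal covering group is a central extension
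$$1\to\langle\zeta\rangle\to E\to G\to1,\qquad\langle\zeta\rangle\cong\Z.$$
The group $G$ is residually finite and $E$ is not. So the intersection of all finite index subgroups of $E$ is a non-trivial subgroup of $\langle\zeta\rangle$. Thus there is $k_0\ge1$ such that
\begin{equation}\label{deligne}
\text{every finite index subgroup of }E\text{ contains }\zeta^{k_0}.
\end{equation}

Let $B_1$ be the closed Hermitian locally symmetric space of $G$. It has real dimension $2d$. The manifold $P_1:=G\backslash\Spin(2,d)/\Spin(d)$ is a principal circle bundle over $B_1$ with $\pi_1(P_1)=E$. Let $\Sigma$ be a closed oriented hyperbolic surface. Over
$$B:=B_1\times\Sigma^d$$
let $\pi:P\to B$ be the tensor product of $P_1$ with the unit tangent bundles of the $d$ copies of $\Sigma$. Its Euler class is $\mathsf e_1+\mathsf e_2$, where $\mathsf e_1$ comes from $B_1$ and $\mathsf e_2$ from $\Sigma^d$, and $\mathsf e_2^d[\Sigma^d]\ne0$.

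We give $P$ the connection form $\alpha$ induced by the homogeneous connections of the factors, and the metric $\pi^*g_B+\alpha^2$, with fibres of length $2\pi$. On each factor the curvature form $\omega(u,v)$ of the connection is a linear function of the Lie bracket $[u,v]$, whereas $-\langle\operatorname{R}(u,v)v,u\rangle$ is a positive multiple of $|[u,v]|^2$. Therefore
\begin{equation}\label{omega}
|\omega(u,v)|^2\le-C^2\langle\operatorname{R}(u,v)v,u\rangle\quad\text{on }B.
\end{equation}

Let $F_0$ be a fibre of the projection $P\to B_1$. For $\ell\ge4d$ put
$$W:=P\times\mathbb T^\ell,\qquad F:=F_0\times\mathbb T^\ell,\qquad n:=\dim F=2d+1+\ell.$$
The manifold $W$ is closed and aspherical. The manifold $F$ is stably parallelizable, hence spin. Spin surgeries of dimensions $0$ and $1$ turn the inclusion $F\to W$ into a smooth map $c:M\to W$ that is bijective on $\pi_1$. Here $M$ is a closed connected spin manifold and $c_*[M]=[F]$. Every dimension $n\ge6d+1$ occurs.

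\medskip
\noindent\textbf{Step 2. A framed multisection.}
The class $\beta:=\sum_{i=0}^d(-1)^i\mathsf e_1^i\mathsf e_2^{d-i}$ satisfies
$$\beta\cup(\mathsf e_1+\mathsf e_2)=\mathsf e_2^{d+1}+(-1)^d\mathsf e_1^{d+1}=0$$
for dimensional reasons. By the Gysin sequence, $\beta$ is the fibre integral of a class $\tilde\beta\in H^{2d+1}(P;\Q)$, and
$$\tilde\beta[F_0]=\pm\mathsf e_2^d[\Sigma^d]\ne0.$$
In particular $[F]\ne0$ in $H_n(W;\Q)$, so $M$ and $M\times M$ are essential.

By (3) there is a smooth map $P\to\Sp^{2d+1}$ of non-zero degree on $F_0$. The preimage of a regular value is a closed oriented submanifold $Y\subset P$ of dimension $2d$ with trivial normal bundle. It has non-zero intersection number with $F_0$. In other words, the projection $Y\to B_1$ has non-zero degree.

\medskip
\noindent\textbf{Step 3. Proof of (a).}
Let $L\ge1$. Below, $C$ denotes constants that do not depend on $L$. Since $\pi_1(B)$ is residually finite and $B$ is non-positively curved, there is a finite covering $\hat B$ with injectivity radius greater than $L$. Let $\hat P$ be the induced covering of $P$, and $\hat Y\subset\hat P$ the preimage of $Y$.

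For $y\in\hat P$ and $v\in T_{\pi(y)}\hat B$, let $s_y(v)$ be the endpoint of the horizontal lift, starting at $y$, of the geodesic $\varsigma\mapsto\exp(\varsigma v)$, $\varsigma\in[0,1]$. Every point above the ball of radius $L$ around $\pi(y)$ can be written as $e^{i\theta}s_y(v)$ with $|v|<L$.

\medskip
\noindent\textbf{Claim:} {\em As functions of this point, $v$ and $\theta$ satisfy $|dv|\le1$ and $|d\theta|\le C$.}

\medskip
\noindent\textit{Proof of the claim.} The first bound holds because the curvature is non-positive. The second is the boundedness of the radial primitive of $\omega$; compare \cite{G91}. Indeed, $\alpha=d\theta+\pi^*\mathfrak a$, where $d\mathfrak a=\omega$ and $\mathfrak a$ vanishes in radial directions. Let $\varphi:[0,\varrho]\to\hat B$ be a radial unit speed geodesic. Since $\hat B$ is locally symmetric, there is a parallel orthonormal frame $\{E_i\}$ of eigenvectors of $-\operatorname{R}(\cdot,\varphi')\varphi'$, with constant eigenvalues $\mu_i^2$. If $J$ is the Jacobi field with $J(0)=0$ and $J(\varrho)=E_i$, then $\mathfrak a(E_i)=\int_0^\varrho\omega(\varphi',J)\,d\varsigma$ at $\varphi(\varrho)$. By \eqref{omega} this is zero if $\mu_i=0$, and otherwise
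$$|\mathfrak a(E_i)|\le C\int_0^\varrho\mu_i\frac{\sinh(\mu_i\varsigma)}{\sinh(\mu_i\varrho)}\,d\varsigma\le C.$$
This proves the claim.\hfill$\circledast$

\medskip
Since $\ell\ge2\dim\hat Y$, there is an embedding $\iota:\hat Y\to\R^\ell$. Let $\nu$ be its normal bundle and $\delta>0$ the radius of a tubular neighbourhood. The bundle
$$\mathcal V:=\nu\oplus T\hat P|_{\hat Y}\cong\nu\oplus T\hat Y\oplus\R^{2d+1}\cong\R^n$$
is trivial. Write its elements as $(y,\xi,v,\theta)$ with $y\in\hat Y$, $\xi\in\nu_y$, $v\in T_{\pi(y)}\hat B$ and $\theta\in\R$. On its open unit disc bundle define
$$\Psi(y,\xi,v,\theta):=\big(e^{i\theta}s_y(Lv),\ \iota(y)+\delta\xi\big)\in\hat P\times\R^\ell.$$
The second component determines $(y,\xi)$, and the first then determines $(v,\theta)$. So $\Psi$ is an open embedding.

Choose a fibrewise isometric trivialization $\Xi:\mathcal V\to\R^n$. On each component of $\hat Y$ we arrange its orientation to be compatible with those of $\hat Y$ and $\hat P\times\R^\ell$. Fix, independently of $L$, a smooth map $\kappa_0:\R^n\to\Sp^n$ that equals $*$ outside the ball of radius $\frac12$ and has a regular value whose only preimage is $0$. The map
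$$\Phi:=\kappa_0\circ\Xi\circ\Psi^{-1}$$
extends by $*$ to a compactly supported smooth map on $\hat P\times\R^\ell$.

On a slice $\hat P\times\{x\}$ the coordinates $y$ and $\xi$ are constant. By the claim, the differential of $\Phi(\cdot,x)$ is the sum of a linear map of rank at most one and norm at most $C$, coming from $\theta$, and a linear map of norm at most $C/L$. Now set
$$f(y',x):=\Phi(y',x/\Omega),\qquad(y',x)\in\hat P\times\R^\ell,$$
with a constant $\Omega$ so large that the derivative of $f$ in $x$ has norm at most $1/L$. Then $\lambda_1\le C$ and $\lambda_2\le C/L$, and so
$$\Dil_2(f)\le C/L.$$

Since its support is compact, $f$ descends to a finite covering $\hat W=\hat P\times\R^\ell/k\Z^\ell$ of $W$ when $k$ is large. The preimage of the regular value is the copy $\{(y,\Omega\iota(y))\}$ of $\hat Y$. The transfer of $[F]$ is the class of a fibre of $\hat W\to B_1$. Hence
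$$\deg_{[F]}f=\pm\deg(\hat Y\to B_1)=\pm\deg(\hat B\to B)\deg(Y\to B_1)\ne0.$$
By \eqref{natural}, the map $f\circ\hat c$ has non-zero degree on a finite covering of $M$. Its $2$-dilation is at most $C/L$, and $L$ is arbitrary. This proves (a).

\medskip
\noindent\textbf{Step 4. Proof of (b).}
By Lemma \ref{small}, applied to $c\times c$, it suffices to show that $[F\times F]$ is small in $W\times W$. Let $\Lambda$ be a subgroup of $\pi_1(W\times W)$ and $X$ the corresponding covering. Suppose that $f:X\to\Sp^{2n}$ is compactly supported and $\deg_{[F\times F]}f\ne0$. Let $\zeta_1$ and $\zeta_2$ be the central elements given by the two circle fibres.

\medskip
\noindent\textbf{Claim:} {\em $\Lambda$ contains $\zeta_1^{k_0}$ and $\zeta_2^{k_0}$.}

\medskip
\noindent\textit{Proof of the claim.} Let $(q_1,q_2):X\to B_1\times B_1$ be the projection, and let $\phi_1,\phi_2:\Lambda\to G$ be the induced homomorphisms. The transfer of $[F\times F]$ is the class of a fibre of $(q_1,q_2)$. It is non-zero, and it is Poincar\'e dual to $q_1^*o\cup q_2^*o$, where now $o$ is the orientation class of $B_1$. Thus
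\begin{equation}\label{nonzero}
q_1^*o\cup q_2^*o\ne0\quad\text{in }H^{4d}(X;\Q)=H^{4d}(\Lambda;\Q).
\end{equation}
The image of $(\phi_1,\phi_2)$ has finite index in $G\times G$. Otherwise $(q_1,q_2)$ would lift to a non-compact covering of $B_1\times B_1$, which has no cohomology in degree $4d$.

So $\phi_1(\Lambda)$ is a torsion-free lattice. Call a normal subgroup of $\Lambda$ \emph{visible} if its image under $\phi_1$ is non-trivial. By (2), this image then has finite index in $G$. Lattices are not abelian, so the commutator of two visible subgroups is visible, and hence so is their intersection.

The kernel of $\phi_2$ is visible, because the image of $(\phi_1,\phi_2)$ has finite index. The kernel of each of the $2d$ projections $\Lambda\to\pi_1(\Sigma)$ is visible as well. If it were not, $\phi_1$ would factor through a group of cohomological dimension at most $2<2d$. This would give $q_1^*o=0$, contrary to \eqref{nonzero}.

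Let $\Lambda_0$ be the intersection of these $2d+1$ kernels. It is visible and lies in $(E\times\Z^\ell)\times(\langle\zeta_2\rangle\times\Z^\ell)$. Its commutator subgroup is visible and lies in the first copy of $E$. Therefore $\Lambda_1:=\Lambda\cap E$ projects onto a finite index subgroup of $G$. If $\Lambda_1\cap\langle\zeta_1\rangle$ were trivial, then $\Lambda_1\times\langle\zeta_1\rangle$ would be a residually finite subgroup of finite index in $E$, which is impossible. So $\Lambda_1$ has finite index in $E$, and \eqref{deligne} gives $\zeta_1^{k_0}\in\Lambda$. The argument for $\zeta_2$ is the same.\hfill$\circledast$

\medskip
The manifold $F\times F$ is a principal $\mathbb T^2$-bundle whose fibres have area $4\pi^2$. By the claim, its preimage in $X$ is a bundle of tori of area at most $4\pi^2k_0^2$ over an oriented $(2n-2)$-manifold. The restriction of $f$ to this preimage has non-zero degree. Lemma \ref{sweep} now gives
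$$\Dil_2(f)\ge\frac{\eta_{2n}}{4\pi^2k_0^2}.$$
This bound depends neither on $\Lambda$ nor on $f$. Hence $[F\times F]$ is small and $M\times M$ is not area-enlargeable. We saw in Step 2 that it is essential. This completes the proof of Theorem \ref{example}.\hfill$\square$

\end{document}
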